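\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage[centering,vscale=0.8,hscale=0.7,letterpaper]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Hilb}{Hilb}
\newcommand{\hvol}{\widehat{\vol}}
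\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Interpolation on K-semistable log Fano cones]{Interpolation and Noether's Bound on K-semistable Log Fano Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\theta$ be the volume density of a K-semistable log Fano cone singularity. We prove that the functions of degree at most $k/\theta-1$ interpolate arbitrary data on every smoothable subscheme of length $k$. The bound is optimal and does not involve the dimension. As applications, we obtain analogues of Noether's degree bound for such cones, an explicit form of their boundedness, and a dimension-free bound on the generators of a smooth affine Calabi--Yau variety with a K-semistable cone at infinity.
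\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
K-semistability of log Fano cone singularities was introduced by Collins--Sz\'ekelyhidi~\cite{CS18} for the study of Sasaki--Einstein metrics. It can be detected by the normalized volume~\cite{Li17,Li18,LX18}, by a local $\delta$-invariant~\cite{XZ21,Hua22}, or by non-Archimedean functionals, and Liu--Wu~\cite{LW24} showed that these criteria agree with the original definition. Every klt singularity degenerates canonically to a K-semistable cone~\cite{XZ25}. Such cones also appear at infinity of complete Calabi--Yau manifolds~\cite{DS17,SZ23}.

A central problem is to understand how far the volume controls the algebra of a K-semistable cone. Xu--Zhuang~\cite{XZ24} proved that the cones of a fixed dimension whose volume is bounded from below form a bounded family. Their proof uses boundedness of complements and the minimal model program, and gives no explicit constants. Related quantitative results include Zhuang's uniform Izumi estimate~\cite{Zhu24}, Han's sharp bound on minimal log discrepancies~\cite{Han26}, and the estimates involving the $F$-signature in~\cite{LP26,Eff26}.

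Invariant theory suggests a much more precise answer. For a finite group $G$, the quotient $\AA^n/G$ has volume density $1/|G|$. Noether's theorem~\cite{Noe15} says that its coordinate ring is generated in degrees at most $|G|$, whatever $n$ is. In this paper we show that bounds of this shape are a consequence of K-semistability alone.

Let $(X=\Spec R,B;\xi)$ be a complex log Fano cone singularity of dimension $n\ge 2$ with vertex $o$. The Reeb field $\xi$ may be irrational. We always scale it so that its log discrepancy is $A(\xi)=n$; on $\AA^n$ with equal weights, the coordinates then have degree one. Write $R_{\le\lambda}$ for the space of functions of degree at most $\lambda$. For a closed point $x\in X$, put
\[
\theta_x\coloneqq \frac{\hvol(x,X,B)}{n^n}\in(0,1],\qquad \theta\coloneqq\theta_o .
\]
If $X$ is the cone over a Sasaki--Einstein manifold, then $\theta$ is the volume of that manifold divided by the volume of the unit sphere. A finite subscheme of $X$ is \emph{smoothable} if it is a flat limit of reduced ones. Our main result is the following.

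\begin{thm}\label{main-interpolation}
Let $(X,B;\xi)$ be K-semistable and let $Z\subset X$ be a finite subscheme. The restriction map $R_{\le\lambda}\to\cO(Z)$ is surjective in each of the following cases:
\begin{enumerate}
\item $Z$ is smoothable of length $k$, and $\lambda=k/\theta-1$;
\item $Z=\{x_1,\dots,x_k\}$ is reduced, and $\lambda=(\theta_{x_1}+\dots+\theta_{x_k})/\theta-1$;
\item $Z$ is defined by the multiplier ideal $\cJ(X,B;\fa^c)$, where $\fa\subset R$ has finite colength and total multiplicity $e(\fa)$, and
\[
\lambda=\frac{c^n\, e(\fa)}{\hvol(o,X,B)}-1 .
\]
\end{enumerate}
\end{thm}

For $X=\AA^n$, part (1) is the classical fact that $k$ points impose independent conditions on polynomials of degree at most $k-1$. The Veronese cones show that the theorem is optimal for all $n$, all $k$ and all $\theta=1/m$; see Remark~\ref{rmk-sharp}. The case $k=2$ already has strong consequences.

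\begin{thm}\label{main-noether}
Let $(X,B;\xi)$ be K-semistable.
\begin{enumerate}
\item For each $x\ne o$ there is a homogeneous $f\in R$ with $f(x)\neq0$ and $0<\deg f\le\theta_x/\theta$.
\item The morphism to affine space defined by $R_{\le 2/\theta-1}$ is finite, injective and locally bi-Lipschitz onto its image, and it embeds the smooth locus of $X$.
\item The algebra $R$ is generated in degrees at most $\max\{1/\theta,\ n(1/\theta-1)\}$. If $X$ is a complete intersection and $B=0$, it is generated in degrees at most $2/\theta-1$.
\end{enumerate}
\end{thm}

In particular, the functions of positive degree at most $1/\theta$ have no common zero other than $o$. For $\AA^n/G$ this is exactly Noether's constant $|G|$. Theorem~\ref{main-noether} gives the boundedness of the underlying pairs in~\cite{XZ24} with explicit constants (Corollary~\ref{cor-bounded}). It also refines Fujita's volume bound for K-semistable Fano varieties (Corollary~\ref{cor-fano}).

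We do not know whether the dimension can be removed from the general bound in (3); see Question~\ref{question}. It can be removed for smooth varieties that are asymptotic to a cone, in the sense of Definition~\ref{defn-asymptotic}.

\begin{thm}\label{main-affine}
Let $U$ be a smooth affine variety with $K_U\sim_\QQ0$ which is asymptotic to a K-semistable Fano cone of volume density $\theta$. Then $\cO(U)$ is generated by functions of degree at most $2/\theta-1$.
\end{thm}

The motivating examples are the affine Calabi--Yau manifolds with Euclidean volume growth studied in~\cite{DS17,SZ23,CH24}. There the degree is the order of growth, and $\theta$ is the asymptotic volume ratio.

The proof of Theorem~\ref{main-interpolation} lets $Z$ fall into the vertex along the torus action. If a function $f$ of large degree is needed for interpolation, then $f$ lies outside a multiplier ideal in the limit. This is witnessed by a valuation $u$ centered at $o$. We then apply the inequality
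\begin{equation}\label{eq-intro}
\bigl(A(u)+u(f)\bigr)^n\vol(u)\ \ge\ (1+\deg f)\cdot\hvol(o,X,B),
\end{equation}
which is the main new ingredient. For $f=1$ it is the volume minimizing property of $\xi$. The use of initial ideals to compare thresholds with multiplicities is due to Musta\c{t}\u{a} and de Fernex--Ein--Musta\c{t}\u{a}~\cite{Mus02,dFEM04}, and was adapted to klt singularities by Li--Xu~\cite{LX20}. The convexity behind~\eqref{eq-intro} is akin to that in~\cite{Li17,HL24}. The factor $1+\deg f$ is gained by first splitting off the powers of $f$.

\subsection*{Organization}
Section~\ref{section: prelim} fixes notation and states the results we quote. Section~\ref{section: mass} attaches a mass to each finite subscheme and shows that it does not increase under the degenerations we use. Inequality~\eqref{eq-intro} is proved in Section~\ref{section: inequality}, and Theorem~\ref{main-interpolation} in Section~\ref{section: interpolation}; both are proved in a form that also covers K-unstable cones. Section~\ref{section: applications} contains Theorems~\ref{main-noether} and~\ref{main-affine} and their corollaries.

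\section{Preliminaries}\label{section: prelim}
We work over $\CC$. Boundaries are effective $\QQ$-divisors, and $A=A_{(X,B)}$ denotes the log discrepancy.

\subsection{Multiplicities and local volumes}
Let $(X=\Spec R,B)$ be an affine klt pair of dimension $n$. For an ideal $\fa\subset R$ of finite colength, we set
\[
e(\fa)\coloneqq\lim_{m\to\infty}\frac{\dim_\CC R/\fa^m}{m^n/n!}.
\]
This is the sum of the Hilbert--Samuel multiplicities of $\fa$ at its zeros. If $\fb_\bullet$ is a graded sequence of ideals with the same finite zero set, then~\cite[Theorem 3.8]{LM09}, applied at each zero, gives
\begin{equation}\label{eq-volmult}
\lim_{m\to\infty}\frac{e(\fb_m)}{m^n}=\lim_{m\to\infty}\frac{\dim_\CC R/\fb_m}{m^n/n!}.
\end{equation}

For a valuation $u$ centered at a closed point $x$, let $\fa_\lambda(u)\coloneqq\{f\in R\mid u(f)\ge\lambda\}$ and $\vol(u)\coloneqq\lim_{\lambda\to\infty} n!\lambda^{-n}\dim_\CC R/\fa_\lambda(u)$. If $\fb$ is $\fm_x$-primary, then $\fb^m\subset\fa_{mu(\fb)}(u)$ for all $m$, and therefore
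\begin{equation}\label{eq-valideal}
u(\fb)^n\vol(u)\le e(\fb).
\end{equation}
The \emph{local volume} $\hvol(x,X,B)$ is the infimum of $A(u)^n\vol(u)$ over the valuations centered at $x$~\cite{Li18}. It is at most $n^n$ by~\cite[Theorem A.4]{LiuX19}. By~\cite[Theorem 27]{Liu18} (see~\cite{LLX20} for pairs),
\begin{equation}\label{eq-liu}
\hvol(x,X,B)=\inf\{\lct(X,B;\fa)^n e(\fa)\mid \fa\text{ is $\fm_x$-primary}\}.
\end{equation}

\subsection{Multiplier ideals}
Let $\fa\subset R$ be a nonzero ideal and $c\in\QQ_{>0}$. The multiplier ideal $\cJ(\fa^c)=\cJ(X,B;\fa^c)$ consists of those $f\in R$ with
\[
A(E)+\ord_E(f)>c\ord_E(\fa)
\]
for every prime divisor $E$ on one, or equivalently any, log resolution of $(X,B,\fa)$. We need two standard properties.

\begin{thm}[{\cite[Section 9.6 and Theorem 9.5.13]{Laz04}}]\label{thm-multiplier}\leavevmode
\begin{enumerate}
\item \textup{(Skoda)} We have $\cJ(\fa^n)\subset\fa$. On a smooth variety of any dimension, $\cJ(\fa^r)\subset\fa$ if $\fa$ is locally generated by $r$ elements.
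\item \textup{(Restriction)} Let $(\cX,\cB)$ be a normal pair with $K_\cX+\cB$ $\QQ$-Cartier. Let $X\subset\cX$ be a normal prime Cartier divisor, contained neither in $\Supp\cB$ nor in the zero locus of an ideal $\fA$. Then
\[
\cJ\bigl(X,\cB|_X;(\fA\cdot\cO_X)^c\bigr)\subset\cJ(\cX,\cB;\fA^c)\cdot\cO_X .
\]
\end{enumerate}
\end{thm}

\subsection{Log Fano cone singularities}
A \emph{log Fano cone singularity} $(X=\Spec R,B;\xi)$ is an affine klt pair with an effective action of a torus $\TT$, such that a fixed point $o$ lies in the closure of every orbit, together with a Reeb field $\xi$. Here $R=\bigoplus_\alpha R_\alpha$ is the weight decomposition, $N$ is the coweight lattice, and a \emph{Reeb field} is a vector $\xi\in N_\RR$ with $\la\xi,\alpha\ra>0$ whenever $\alpha\ne0$ and $R_\alpha\ne0$. Reeb fields form an open cone. We write $\fm$ for the ideal of $o$, and we assume $n\geq2$ and $A(\xi)=n$ throughout.

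A nonzero $f\in R_\alpha$ is called \emph{homogeneous} of degree $\deg f\coloneqq\la\xi,\alpha\ra$. The space $R_{\le\lambda}$ is spanned by the homogeneous functions of degree at most $\lambda$, and
\[
\dim R_{\le\lambda}\sim\vol(\xi)\frac{\lambda^n}{n!}\qquad(\lambda\to\infty).
\]

Let $u$ be a $\TT$-invariant divisorial valuation centered at $o$. A basis $(g_i)$ of $R$ is \emph{adapted to $u$} if the $g_i$ are homogeneous and their leading terms form a basis of $\gr_uR$. The limit
\[
S(u;\xi)\coloneqq\lim_{\lambda\to\infty}\frac{1}{\lambda\dim R_{\le\lambda}}\sum_{\deg g_i\le\lambda}u(g_i)
\]
exists and does not depend on the adapted basis; see~\cite{XZ21} and~\cite[Section 4]{LW24}. We put $\bar S(u)\coloneqq(n+1)S(u;\xi)$. K-semistability will enter only through the next statement.

\begin{thm}\label{thm-valuative}
If $(X,B;\xi)$ is K-semistable, then $\vol(\xi)=\theta$, and $A(u)\ge\bar S(u)$ for every $\TT$-invariant divisorial valuation $u$ centered at $o$.
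\end{thm}
The first assertion is~\cite[Theorem 2.34]{LX18}. For the second, see~\cite[Theorem 1.2 and Section 4]{LW24}, which builds on~\cite[Theorem 3.10]{XZ21} and~\cite{Hua22}.

\begin{lem}\label{lem-laplace}
Let $(g_i)$ be adapted to $u$. As $t\to0^+$,
\begin{align*}
t^n\sum_ie^{-t\deg g_i}&\to\vol(\xi), & t^{n+1}\sum_i(\deg g_i)\,e^{-t\deg g_i}&\to n\vol(\xi),\\
t^n\sum_ie^{-tu(g_i)}&\to\vol(u), & t^{n+1}\sum_iu(g_i)\,e^{-t\deg g_i}&\to\bar S(u)\vol(\xi).
\end{align*}
\end{lem}
\begin{proof}
Suppose that a locally finite positive measure $\nu$ on $[0,\infty)$ satisfies $\lambda^{-p}\nu([0,\lambda])\to a$. Integration by parts and dominated convergence give $t^p\int e^{-t\lambda}d\nu\to p!\,a$. The four limits are instances of this. For the one involving $\vol(u)$, note that $\#\{i\mid u(g_i)<\lambda\}=\dim R/\fa_\lambda(u)$.
\end{proof}

\section{The mass of a finite subscheme}\label{section: mass}
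In this section $(X=\Spec R,B)$ is any affine klt pair of dimension $n$.

\begin{defn}
The \emph{mass} of an ideal $I\subset R$ of finite colength, or of the subscheme it defines, is
\[
\mass(I)\coloneqq\inf\Bigl\{\frac{c^ne(\fa)}{n^n}\Bigm| \fa\subset R\text{ has finite colength},\ c\in\QQ_{>0},\ \cJ(\fa^c)\subset I\Bigr\}.
\]
\end{defn}
Components of $\fa$ away from the subscheme can be discarded, so the mass depends only on a neighborhood of the subscheme.

\begin{lem}\label{lem-mass}
We have $\mass(I)\le e(I)$. A reduced subscheme $\{x_1,\dots,x_k\}$ has mass at most $\sum_i\theta_{x_i}$.
\end{lem}
\begin{proof}
The first claim is Skoda's theorem, with $\fa=I$ and $c=n$. For the second, let $\fa_i$ be an $\fm_{x_i}$-primary ideal with log canonical threshold $c_i\in\QQ_{>0}$. Choose $c$ such that each $m_i\coloneqq c_i/c$ is an integer, and put $\fa\coloneqq\prod_i\fa_i^{m_i}$. Then $\cJ(\fa^c)$ vanishes at every $x_i$, and $c^ne(\fa)=\sum_ic_i^ne(\fa_i)$. Now apply~\eqref{eq-liu}.
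\end{proof}

\subsection{Specialization}
Let $0\in C$ be a smooth pointed affine curve and $\cX\to C$ a flat morphism from a normal affine variety. Let $\cB$ be a boundary with $K_\cX+\cB$ $\QQ$-Cartier. Assume that the fiber over $0$ is $X$, that $X\not\subset\Supp\cB$, and that $\cB|_X=B$. For an ideal $\cI$ on $\cX^\circ\coloneqq\cX\setminus X$, we denote by $\widetilde\cI$ the largest ideal on $\cX$ which restricts to $\cI$, and we put $\lim\cI\coloneqq\widetilde\cI\cdot\cO_X$.

\begin{prop}\label{prop-specialization}
Let $\fA$ and $\cI$ be ideals on $\cX^\circ$ with $\cJ(\cX^\circ,\cB;\fA^c)\subset\cI$. Assume that on the generic fiber $\fA$ has finite colength and multiplicity $e$, where dimensions are taken over $\CC(C)$. Then the ideals $\fb_m\coloneqq\lim(\fA^m)$ have finite colength, and
\[
\cJ(\fb_m^{c/m})\subset\lim\cI\quad\text{for all }m\geq1,\qquad \lim_{m\to\infty}\frac{e(\fb_m)}{m^n}\le e .
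\]
In particular, $\mass(\lim\cI)\le c^ne/n^n$.
\end{prop}
\begin{proof}
Put $\fA_m\coloneqq\widetilde{\fA^m}$. By maximality, $\fA_m\fA_{m'}\subset\fA_{m+m'}$ and $\fA_m\subset\fA_1$. Hence $\fb_\bullet$ is a graded sequence of ideals with the same zero set. A uniformizer at $0\in C$ is a nonzerodivisor on $\cO_\cX/\fA_m$. Thus linearly independent elements of $R/\fb_m$ lift to elements that are linearly independent over $\CC(C)$. It follows that $\dim R/\fb_m$ is at most the colength of $\fA^m$ on the generic fiber. The inequality for multiplicities now follows from~\eqref{eq-volmult}.

The ideal $\cJ(\cX,\cB;\fA_m^{c/m})$ restricts on $\cX^\circ$ to $\cJ(\cX^\circ,\cB;\fA^c)\subset\cI$. It is therefore contained in $\widetilde\cI$. The restriction theorem gives $\cJ(\fb_m^{c/m})\subset\lim\cI$.
\end{proof}

\begin{cor}\label{cor-smoothable}
A smoothable subscheme $Z\subset X$ of length $k$ has mass at most $k$.
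\end{cor}
\begin{proof}
Let $X'$ be the smooth locus of $X\setminus\Supp B$. The reduced subschemes supported in $X'$ are dense among the smoothable ones in $\Hilb^k(X)$. So $Z$ is the fiber over $0$ of a subscheme of $X\times C$, finite and flat over $C$, whose other fibers are reduced and lie in $X'$. Over $C\setminus\{0\}$ this subscheme is smooth of codimension $n$. Its ideal $\cI$ thus satisfies $\cJ(\cI^n)\subset\cI$, and it has multiplicity $k$ on the generic fiber. By flatness, $\lim\cI$ is the ideal of $Z$. Apply Proposition~\ref{prop-specialization} with $\fA=\cI$ and $c=n$.
\end{proof}

For complete intersections we can deform the ambient variety as well.

\begin{cor}\label{cor-lci}
Assume that $B=0$ and that $X$ is a local complete intersection at $x$. Then every subscheme $Z$ of length two supported at $x$ has mass at most $2$.
\end{cor}
\begin{proof}
Near $x$, write $X=\{F_1=\dots=F_r=0\}$ in a smooth variety $W$ of dimension $n+r$, with $F_j\in\fm_{W,x}^2$. Choose $\ell_1,\dots,\ell_r$ which vanish on $Z$ and have independent differentials at $x$. Let $\cX$ be a small affine neighborhood of $(x,0)$ in
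\[
\{F_1+t\ell_1=\dots=F_r+t\ell_r=0\}\subset W\times\AA^1 .
\]
It is a local complete intersection, flat over $\AA^1$, and normal because its central fiber is. It contains $Z\times C$ for a neighborhood $C$ of $0$, and we restrict to $C$. For $t\neq0$ the fiber is smooth at $x$. Hence the ideal $\cI$ of $Z\times(C\setminus\{0\})$ is locally generated by $n$ elements, and has multiplicity $2$ on the generic fiber. Apply Skoda's theorem and Proposition~\ref{prop-specialization} with $\fA=\cI$ and $c=n$.
\end{proof}

\subsection{Initial ideals}\label{subsection: initial}
Let $(U,B_U)$ be an affine klt pair. Suppose that $\cO(U)$ has an increasing, exhaustive and multiplicative filtration $(F_j)_{j\ge0}$ with associated graded ring $R$. Then $\cX\coloneqq\Spec\bigoplus_jF_jt^j$ is flat over $\AA^1$, its central fiber is $X$, and $\cX^\circ=U\times\GG_m$. It is normal since $X$ and $U$ are. Let $\cB$ be the closure of $B_U\times\GG_m$. We call the filtration \emph{admissible} if $K_\cX+\cB$ is $\QQ$-Cartier and $\cB|_X=B$.

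For an ideal $I\subset\cO(U)$, the limit of $I[t^{\pm1}]$ is the \emph{initial ideal} $\ini(I)\subset R$, which is spanned by the top degree terms of the elements of $I$. Proposition~\ref{prop-specialization} therefore specializes to the following.

\begin{cor}\label{cor-initial}
Assume that the filtration is admissible. Let $\fa,I\subset\cO(U)$ have finite colength, with $\cJ(\fa^c)\subset I$, and let $\varepsilon>0$. For $m\gg0$, the ideal $\fb\coloneqq\ini(\fa^m)$ and the number $c'\coloneqq c/m$ satisfy
\[
\cJ(\fb^{c'})\subset\ini(I),\qquad (c')^ne(\fb)\le c^ne(\fa)+\varepsilon .
\]
In particular, $\mass(\ini(I))\le\mass(I)$.\qed
\end{cor}

The basic example is a log Fano cone $(U,B_U)=(X,B)$, filtered by the degree with respect to an integral Reeb field $\eta$. Here $(\cX,\cB)\cong(X,B)\times\AA^1$, so the filtration is admissible. We write $\ini_\eta$ for the resulting operation on ideals of $R$.

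\section{A weighted volume inequality}\label{section: inequality}
Let $(X,B;\xi)$ be a log Fano cone singularity. In this section and the next we fix $\delta\in(0,1]$ such that
\begin{equation}\label{eq-delta}
A(u)\ge\delta\,\bar S(u)
\end{equation}
for all $\TT$-invariant divisorial valuations $u$ centered at $o$. In the notation of~\cite[Section 4]{LW24} one can take $\delta=\min\{1,\delta(X,B;\xi)\}$. In the K-semistable case we take $\delta=1$.

The first estimate uses no stability assumption.

\begin{prop}\label{prop-jensen}
Let $u$ be a $\TT$-invariant divisorial valuation centered at $o$, and let $f$ be homogeneous of degree $D>0$. Put $\rho\coloneqq u(f)/D$ and $\sigma\coloneqq\bar S(u)-\rho$. Then $\sigma>0$ and
\[
\rho\Bigl(\frac{\sigma}{n-1}\Bigr)^{n-1}\vol(u)\ge\vol(\xi).
\]
\end{prop}
\begin{proof}
The ring $\gr_uR$ is a domain, graded by the weights of $\TT$ and by the values of $u$. Let $\bar f$ be the leading term of $f$. Choose homogeneous functions $h_k\in R$ whose leading terms map to a basis of $\gr_uR/(\bar f)$. These leading terms generate $\gr_uR$ over $\CC[\bar f]$, by induction on the degree. They are independent over $\CC[\bar f]$ because $\bar f$ is a nonzerodivisor. Hence $(f^jh_k)_{j\ge0,\,k}$ is a basis of $R$ adapted to $u$.

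We apply Lemma~\ref{lem-laplace} to this basis. Summing the geometric series in $j$, we find for every $b>0$ that, as $t\to0^+$,
\begin{equation}\label{eq-partition}
t^{n-1}\sum_ke^{-t\deg h_k}\to D\vol(\xi),\qquad
t^{n-1}\sum_ke^{-tb\,u(h_k)}\to b^{1-n}u(f)\vol(u).
\end{equation}
Give the pair $(j,k)$ a probability proportional to $e^{-t(jD+\deg h_k)}$, and write $\EE_t$ for the expectation. This is a product measure, and $t\,\EE_t[j]=t/(e^{tD}-1)\to1/D$. By Lemma~\ref{lem-laplace},
\[
t\,\EE_t[jD+\deg h_k]\to n,\qquad t\,\EE_t[j\,u(f)+u(h_k)]\to\bar S(u).
\]
Subtracting the contribution of $j$ gives
\begin{equation}\label{eq-means}
t\,\EE_t[\deg h_k]\to n-1,\qquad t\,\EE_t[u(h_k)]\to\sigma .
\end{equation}

Jensen's inequality yields
\[
\frac{\sum_ke^{-tb\,u(h_k)}}{\sum_ke^{-t\deg h_k}}
=\EE_t\bigl[e^{t\deg h_k-tb\,u(h_k)}\bigr]
\ge\exp\bigl(t\,\EE_t[\deg h_k]-tb\,\EE_t[u(h_k)]\bigr).
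\]
Letting $t\to0^+$ and using~\eqref{eq-partition} and~\eqref{eq-means}, we obtain
\[
\rho\vol(u)\ge\vol(\xi)\,b^{n-1}e^{n-1-b\sigma}\qquad\text{for all }b>0 .
\]
If $\sigma\le0$, the right hand side would be unbounded as $b\to\infty$. So $\sigma>0$, and the choice $b=(n-1)/\sigma$ finishes the proof.
\end{proof}

\begin{thm}\label{thm-weighted}
For every $\TT$-invariant divisorial valuation $u$ centered at $o$ and every homogeneous $f\in R$,
\[
\Bigl(\frac{A(u)+u(f)}{n}\Bigr)^n\vol(u)\ge\delta^{n-1}(\delta+\deg f)\vol(\xi).
\]
\end{thm}
\begin{proof}
Assume first that $D=\deg f>0$, and keep the notation above. By~\eqref{eq-delta},
\[
A(u)+u(f)\ge\delta(\sigma+\rho)+D\rho=(n-1)\cdot\frac{\delta\sigma}{n-1}+(\delta+D)\rho .
\]
The inequality of arithmetic and geometric means gives
\[
\Bigl(\frac{A(u)+u(f)}{n}\Bigr)^n\ge\delta^{n-1}(\delta+D)\cdot\rho\Bigl(\frac{\sigma}{n-1}\Bigr)^{n-1},
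\]
and we conclude by Proposition~\ref{prop-jensen}. If $f$ is constant, define $\rho$ and $\sigma$ using any nonconstant homogeneous function, and argue in the same way from $A(u)\ge\delta\sigma+\delta\rho$.
\end{proof}

By Theorem~\ref{thm-valuative}, this is~\eqref{eq-intro} when the cone is K-semistable.

\section{Interpolation on log Fano cones}\label{section: interpolation}
We now combine the two previous sections.

\begin{thm}\label{thm-general}
Let $(X,B;\xi)$ be a log Fano cone singularity satisfying~\eqref{eq-delta}, and let $I\subset R$ have finite colength. Then
\[
R=R_{\le\lambda}+I\qquad\text{for}\qquad\lambda=\frac{\mass(I)}{\delta^{n-1}\vol(\xi)}-\delta .
\]
In the K-semistable case, this holds with $\lambda=\mass(I)/\theta-1$.
\end{thm}
\begin{proof}
The proof has three steps.

\emph{Step 1: Degenerating $I$.} Choose integral Reeb fields $\eta_1,\dots,\eta_r$ which span $N_\RR$. Put $I_0\coloneqq I$ and $I_i\coloneqq\ini_{\eta_i}(I_{i-1})$. An initial ideal for $\eta_i$ is invariant under $\eta_i$. Moreover, taking powers and initial ideals preserves invariance under any subgroup of $\TT$. Fix $\varepsilon>0$. Starting from a nearly optimal pair in the definition of $\mass(I)$ and applying Corollary~\ref{cor-initial} $r$ times, we find a $\TT$-invariant ideal $\fb$ of finite colength and $c>0$ with
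\[
\cJ(\fb^c)\subset I_r,\qquad \frac{c^ne(\fb)}{n^n}\le\mass(I)+\varepsilon .
\]
Since $o$ is the only finite $\TT$-orbit, $\fb$ has no zero other than $o$.

\emph{Step 2: We have $R=R_{\le\lambda}+I_r$.} Let $f\notin I_r$ be homogeneous. Then $f\notin\cJ(\fb^c)$. So on a $\TT$-equivariant log resolution of $(X,B,\fb)$ there is a prime divisor $E$ such that $u=\ord_E$ satisfies
\[
A(u)+u(f)\le c\,u(\fb).
\]
As $(X,B)$ is klt, this forces $u(\fb)>0$. Thus $E$ lies over $o$, and it is $\TT$-invariant because $\TT$ is connected. By Theorem~\ref{thm-weighted} and~\eqref{eq-valideal},
\[
\delta^{n-1}(\delta+\deg f)\vol(\xi)\le\frac{c^nu(\fb)^n\vol(u)}{n^n}\le\frac{c^ne(\fb)}{n^n}\le\mass(I)+\varepsilon .
\]
The ideal $I_r$ does not depend on $\varepsilon$, so $\deg f\le\lambda$.

\emph{Step 3: Returning to $I$.} We claim that $R=R_{\le\lambda}+I_i$ implies $R=R_{\le\lambda}+I_{i-1}$. Let $g\in R$ have top $\eta_i$-degree $j$. Both $R_{\le\lambda}$ and $I_i$ are graded for $\eta_i$. Hence the top term of $g$ equals $p+q$, where $p\in R_{\le\lambda}$ and $q\in I_i$ have pure $\eta_i$-degree $j$. Choose $\tilde q\in I_{i-1}$ with top term $q$, taking $\tilde q=0$ if $q=0$. Then $g-p-\tilde q$ has smaller top degree, and the claim follows by induction on $j$. Descending induction on $i$ completes the proof.
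\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-interpolation}]
Apply Theorem~\ref{thm-general}. The mass of $Z$ is at most $k$ in case (1), by Corollary~\ref{cor-smoothable}. It is at most $\sum_i\theta_{x_i}$ in case (2), by Lemma~\ref{lem-mass}. It is at most $c^ne(\fa)/n^n$ in case (3), by definition.
\end{proof}

\begin{remark}\label{rmk-sharp}
Let $X=\AA^n/\mu_m$, where $\mu_m$ acts by scalars. Then $\theta=1/m$, and the degrees that occur in $R$ are the multiples of $m$. A line through the vertex has coordinate ring $\CC[y]$ with $\deg y=m$. Interpolation at $k$ points on this line therefore requires degree $(k-1)m$. If one of the points is $o$, this is exactly the number in Theorem~\ref{main-interpolation}(2). Part (1) also gives the smallest possible space, since $R_{\le km-1}=R_{\le(k-1)m}$.
\end{remark}

\section{Degree bounds}\label{section: applications}
\subsection{K-semistable cones}
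\begin{proof}[Proof of Theorem~\ref{main-noether}]
(1) Theorem~\ref{main-interpolation}(2), applied to $\{o,x\}$, gives $g\in R_{\le\theta_x/\theta}$ with $g(o)=0$ and $g(x)=1$. Some homogeneous component of $g$ has positive degree and does not vanish at $x$.

Put $D\coloneqq1/\theta$, and let $\fb$ be the ideal generated by $\fm\cap R_{\le D}$. By (1), $\fb$ is $\fm$-primary. Hence $R$ is a finite module over the subalgebra $\CC[R_{\le D}]$.

(2) Let $\Phi$ be the morphism in question. It is finite because $2/\theta-1\ge D$. By Theorem~\ref{main-interpolation}(1), it embeds every smoothable subscheme of length two. So $\Phi$ is injective, and it is unramified on the smooth locus. Being finite, it embeds the smooth locus.

To measure distances, fix a closed embedding of $X$ in an affine space and extend $\Phi$ to a polynomial map. Suppose that $x_j\ne y_j$ stay in a compact subset of $X$ and $|\Phi(x_j)-\Phi(y_j)|/|x_j-y_j|\to0$. After passing to a subsequence, $x_j$ and $y_j$ converge, and $(x_j-y_j)/|x_j-y_j|$ converges to a unit vector $\tau$. The two limit points coincide by injectivity, and $d\Phi(\tau)=0$ there. But $\tau$ spans a subscheme of length two which is the limit of the $\{x_j,y_j\}$, and so is smoothable. This contradiction shows that $\Phi$ is bi-Lipschitz on compact sets.

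(3) Let $u$ be a $\TT$-invariant divisorial valuation centered at $o$. Since $R$ is finite over $\CC[R_{\le D}]$, there is a constant $a$ such that
\begin{equation}\label{eq-powers}
g\in\fb^j\quad\text{for all homogeneous $g$ with }\deg g\ge jD+a .
\end{equation}
Applying this to large powers of $g$ shows that $u(g)\ge u(\fb)\deg g/D$ for all homogeneous $g$. By Lemma~\ref{lem-laplace} and Theorem~\ref{thm-valuative}, it follows that $A(u)\ge\bar S(u)\ge n\,u(\fb)/D$. If $f$ is homogeneous of degree greater than $n(D-1)$, we get
\[
A(u)+u(f)\ge\frac{n+\deg f}{D}\,u(\fb)>n\,u(\fb).
\]
Using an equivariant log resolution and Skoda's theorem, we conclude that $f\in\cJ(\fb^n)\subset\fb$. If also $\deg f>D$, then $f\in\fm\fb\subset\fm^2$. This proves the first bound.

If $X$ is a complete intersection and $B=0$, then Corollary~\ref{cor-lci} and Theorem~\ref{thm-general} show that no nonzero tangent vector at $o$ kills $R_{\le2/\theta-1}$. Hence $\fm\cap R_{\le2/\theta-1}$ spans $\fm/\fm^2$, and it generates $R$.
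\end{proof}

\begin{cor}\label{cor-bounded}
Let $(X,B=\sum_ib_iB_i;\xi)$ be K-semistable. There is a $\TT$-equivariant closed embedding $X\subset\AA^q$ with $q\le\theta^{1-n}+n-1$, such that the closures in $\PP^q$ satisfy
\[
\deg\overline X\le n^n\theta^{1-n},\qquad\sum_ib_i\deg\overline{B_i}\le n^n\theta^{1-n}.
\]
\end{cor}
\begin{proof}
Let $D=1/\theta$. By~\eqref{eq-powers}, $e(\fm)\le D^n\vol(\xi)=\theta^{1-n}$. As $R$ is Cohen--Macaulay, Abhyankar's inequality gives $\dim\fm/\fm^2\le e(\fm)+n-1$. Embed $X$ by a minimal set of homogeneous generators. Their degrees are at most $nD$, so polynomials of degree at most $j$ restrict into $R_{\le jnD}$. Comparing Hilbert functions gives
\[
\deg\overline X\le(nD)^n\theta,\qquad\deg\overline{B_i}\le(nD)^{n-1}\vol(\xi|_{B_i}).
\]

It remains to show that $\sum_ib_i\vol(\xi|_{B_i})\le n$. Choose algebraically independent homogeneous functions $g_1,\dots,g_n$ of degree at most $D$. For $m$ sufficiently divisible, let $s$ be a homogeneous generator of $\cO_X(m(K_X+B))$. Its degree is $mA(\xi)=mn$ by~\cite[Lemma 2.18]{LX18}. Then $h\coloneqq(dg_1\wedge\dots\wedge dg_n)^{\otimes m}/s$ is a homogeneous function with $\operatorname{div}(h)\ge mB$ and $\deg h\le mn(D-1)$. The graded ring $R/(h)$ has volume $\theta\deg h$, and the volume is additive over components. Hence $\sum_ib_i\vol(\xi|_{B_i})\le\theta n(D-1)\le n$.
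\end{proof}

In particular, if $n$ is fixed, and $\theta$ and the $b_i$ are bounded away from zero, then the pairs $(X,\Supp B)$ form a bounded family; compare~\cite[Theorem 1.1]{XZ24}.

\begin{question}\label{question}
Is the coordinate ring of every K-semistable log Fano cone generated in degrees at most $1/\theta$?
\end{question}
Our method sees only the span of the tangent vectors at $o$ which have small mass. We do not know whether this is the whole tangent space in general.

\subsection{Log Fano pairs}
\begin{cor}[compare \cite{Fuj18,Liu18}]\label{cor-fano}
Let $(V,B_V)$ be a K-semistable log Fano pair of dimension $d\geq1$. Let $L$ be a $\QQ$-Cartier Weil divisor with $-(K_V+B_V)\sim_\QQ rL$ for some $r>0$. For each $p\in V$ there is an integer $k\ge1$ with
\[
k\cdot(-K_V-B_V)^d\le(d+1)^d
\]
such that some member of $|kL|$ does not pass through $p$.
\end{cor}
\begin{proof}
Let $X=\Spec\bigoplus_kH^0(V,kL)$, and let $B$ be the cone over $B_V$. With its natural grading, this is a K-semistable log Fano cone of dimension $n=d+1$; see~\cite[Section 3.3]{LW24}. In our normalization $H^0(V,kL)$ has degree $kn/r$, and $\theta=r(-K_V-B_V)^d/n^n$. Apply Theorem~\ref{main-noether}(1) at a point over $p$. The inequality $kn/r\le1/\theta$ is the asserted one.
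\end{proof}

The bound is attained for every $m\geq1$ and $d\ge2$ by the quotient $V=\PP(1^d,m)$ of $\PP^d$, with its branch boundary. Indeed, the volume is $(d+1)^d/m$, and $L=\cO(1)$ has Cartier index $m$ at the vertex.

\subsection{Affine Calabi--Yau varieties}
\begin{defn}\label{defn-asymptotic}
An affine variety $U$ is \emph{asymptotic} to a Fano cone $(X=\Spec R;\xi)$, with zero boundary, if it carries a function $\deg\colon\cO(U)\setminus\{0\}\to\RR_{\ge0}$ such that $-\deg$ is a valuation trivial on $\CC$, and
\[
\bigoplus_\lambda\cO(U)_{\le\lambda}/\cO(U)_{<\lambda}\cong R
\]
as algebras graded by degree.
\end{defn}

\begin{proof}[Proof of Theorem~\ref{main-affine}]
We first replace the real filtration by an integral one. Choose $y_1,\dots,y_q\in\cO(U)$ of positive degree whose top terms generate $R$. Let $\Sigma$ be a set of monomials in the $y_i$ whose top terms form a basis of $R$. Then $\Sigma$ is a basis of $\cO(U)$. The relations among the top terms are generated by finitely many weighted homogeneous polynomials $P_j$. In $\cO(U)$ we have $P_j(y)=Q_j(y)$, where every monomial of $Q_j$ has smaller degree than $P_j$.

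Let $\eta$ be a rational Reeb field close to $\xi$, lying in the smallest rational subspace of $N_\RR$ that contains $\xi$. Weights with the same $\xi$-degree then have the same $\eta$-degree, so every monomial has an $\eta$-degree. If $\eta$ is close enough to $\xi$, the monomials of $Q_j$ also have smaller $\eta$-degree than $P_j$. Rescale $\eta$ to be integral, and let $F_l\subset\cO(U)$ be the span of the monomials of $\eta$-degree at most $l$. Using the relations and induction on $l$, we see that $F_l$ is spanned by the elements of $\Sigma$ of $\eta$-degree at most $l$. Hence the associated graded ring of $(F_l)$ is again $R$.

This filtration is admissible in the sense of Section~\ref{subsection: initial}. Indeed, a multiple of $K_\cX$ is trivial on $\cX^\circ=U\times\GG_m$, and the central fiber is a principal prime divisor, so $K_\cX\sim_\QQ0$.

Put $\lambda\coloneqq2/\theta-1$, and let $I\subset\cO(U)$ have colength two. As $U$ is smooth, $e(I)=2$. Lemma~\ref{lem-mass} and Corollary~\ref{cor-initial} give $\mass(\ini(I))\le2$. By Theorem~\ref{thm-general}, $R=R_{\le\lambda}+\ini(I)$. An element of $R_{\le\lambda}$ of pure $\eta$-degree $l$ lifts, by means of $\Sigma$, to $F_l\cap\cO(U)_{\le\lambda}$. The induction in Step 3 of the proof of Theorem~\ref{thm-general} therefore gives
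\[
\cO(U)=\cO(U)_{\le\lambda}+I .
\]
Thus the morphism defined by $\cO(U)_{\le\lambda}$ separates points and tangent vectors.

Finally, $R$ is finite over $\CC[R_{\le\lambda}]$ by Theorem~\ref{main-noether}. Lifting module generators and arguing by induction on the degree, we see that $\cO(U)$ is finite over $\CC[\cO(U)_{\le\lambda}]$. A finite morphism which separates points and tangent vectors is a closed embedding. Hence $\cO(U)=\CC[\cO(U)_{\le\lambda}]$.
\end{proof}

\end{document}
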